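# A linear estimate for scalar curvature under rough perturbations of the metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any $C^2$ metric $g_0$ on a ball of any dimension, we prove $\inf(R_g-R_{g_0})\le C\|g-g_0\|_{L^1}$ for all metrics $g$ within a fixed, arbitrarily large, bi-Lipschitz distance of $g_0$. The linear rate is optimal, and the scale-invariant form of the estimate implies the square-root estimates of Mazurowski–Yao and Lee. We deduce it from an inequality for Lipschitz maps of nonzero degree. It follows in every dimension that scalar curvature lower bounds are preserved under uniformly bi-Lipschitz convergence in measure, as Gromov suggested.

## 1. Introduction

### Previous results

Gromov [G1] proved that lower bounds on the scalar curvature $R$ pass to $C^0$ limits, and Bamler [B] gave a proof by Ricci flow. In [G2, §3.1.3], Gromov conjectured that for smooth metrics on the unit ball $\mathbb B\subset\mathbb R^n$, with $g$ close to $g_0$,
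$$\inf_{\mathbb B}R_g\le R_{g_0}(0)+C(g_0)\|g-g_0\|_{C^0}^{\alpha}\tag{1.1}$$
with $\alpha=1$. He also asked whether lower bounds survive uniformly bi-Lipschitz convergence in measure. To my knowledge, the best results so far are the following.

* Mazurowski and Yao [MY1] showed that $\alpha\le\frac12$ is necessary in general, and proved (1.1) with $\alpha=\frac12$ for $n=3$. For $n=3$ they also bounded $\inf(R_g-R_{g_0})$ by $C\|g-g_0\|_{C^0}^q$, with any $q<\frac12$ for $C^2$ metrics and with $q=1$ for smooth rotationally symmetric $g_0$.
* Lee [L] proved (1.1) with $\alpha=\frac12$ for all $n\ge3$, and an $L^p$ version with exponent $2/(4+n/p)$. He assumes that $\|g-g_0\|_{C^0}$ is small and uses two derivatives of the curvature of $g_0$. This answers the question on convergence in measure for bi-Lipschitz constants close to $1$.
* For $n=3$, Mazurowski and Yao [MY3] answered that question for arbitrary bi-Lipschitz constants, without a rate. They also treated $L^p$ convergence of the metrics and their inverses, for large $p$ and under an entropy hypothesis, and asked whether this hypothesis can be dropped.
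* For $n=3$, they showed in [MY2] that lower bounds pass to limits under almost $1$-Lipschitz surjections with converging volumes, again without a rate.

### New results

Call an open geodesic ball $(B,g_0)$ of radius $r$ *regular* if $g_0$ is smooth, $|\sec_{g_0}|\le r^{-2}$ on $B$, and the exponential map at the centre is a diffeomorphism from the $r$-ball onto $B$. For a map $F$ between oriented Riemannian $n$-manifolds, let
$$\delta(x)=\operatorname{dist}(dF_x,SO)$$
be the distance, in operator norm, from $dF_x$ to the orientation-preserving linear isometries.

**Theorem 1.** *Let $n\ge2$ and $\Lambda\ge1$. Let $(B^n,g_0)$ be a regular ball of radius $r$, and let $(N^n,g)$ be a smooth Riemannian spin manifold without boundary. If $F:N\to B$ is a smooth proper map of nonzero degree with $|dF|\le\Lambda$, then*
$$\inf_N\,(R_g-R_{g_0}\circ F)\le C(n,\Lambda)\,r^{-n-2}\int_N\delta\,dv_g .$$

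There is no smallness assumption and no lower bound on $dF$. When $F$ is the identity of a ball, the spin condition is automatic. The second theorem needs no pointwise bound at all. Tensor norms are taken with respect to $g_0$.

**Theorem 2.** *For $n\ge3$ there are $\varepsilon_n,C_n>0$ with the following property. If $g$ is a smooth metric on a regular ball $(B^n,g_0)$ of radius $r$, and*
$$\varepsilon:=\Big(r^{-n}\int_B\big(|g-g_0|+|g^{-1}-g_0^{-1}|\big)^{n^2}dv_{g_0}\Big)^{1/n^2}\le\varepsilon_n,$$
*then $\inf_B(R_g-R_{g_0})\le C_nr^{-2}\varepsilon$.*

In the setting of (1.1), Theorem 1 gives the following.

**Corollary 3.** *Let $n\ge2$ and $1\le p\le\infty$. Let $g_0,g$ be $C^2$ metrics on $\mathbb B$ with $\Lambda^{-2}g_0\le g\le\Lambda^2g_0$. The following hold with constants $C$ that depend on $g_0$ and $\Lambda$ but not on $g$, $x$ or $r$.*

*(a) For every Euclidean ball $B_r(x)\subset B_{1/2}(0)$,*
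$$\inf_{B_r(x)}(R_g-R_{g_0})\le Cr^{-2-n/p}\|g-g_0\|_{L^p(B_r(x))}.$$
*In particular, $\inf_{\mathbb B}(R_g-R_{g_0})\le C\|g-g_0\|_{L^1}$.*

*(b) If $R_{g_0}\le R_{g_0}(0)$ on some nonempty open set, then*
$$\inf_{\mathbb B} R_g\le R_{g_0}(0)+C\|g-g_0\|_{L^1}.$$

*(c) If $R_{g_0}(x)\le R_{g_0}(0)+O(|x|^k)$ as $x\to0$, for some $k>0$, then*
$$\inf_{\mathbb B} R_g\le R_{g_0}(0)+C\|g-g_0\|_{L^p}^{k/(k+2+n/p)}.$$

By (b), Gromov's original conjecture $\alpha=1$ is true whenever $R_{g_0}$ is constant or $0$ is not a global minimum point of $R_{g_0}$. If $g_0$ is smooth and $0$ is a minimum point, (c) applies with $k=2$. Thus the main theorem of [MY1] and the exponents of [L] follow, now for every $\Lambda$. The rates in (a) and (c) are optimal (§7).

**Corollary 4.** *Let $g_j,g_0$ be smooth metrics on a manifold $M^n$, with $R_{g_j}\ge\kappa$ for a continuous function $\kappa$. Then $R_{g_0}\ge\kappa$ in each of the following cases.*

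*(a) $g_j\to g_0$ locally in measure, and $\Lambda^{-2}g_0\le g_j\le\Lambda^2g_0$.*

*(b) $M$ is closed, $g_j\to g_0$ in measure, $g_j\ge\Lambda^{-2}g_0$, and $\operatorname{Vol}(g_j)\to\operatorname{Vol}(g_0)$.*

*(c) $n\ge3$, and $g_j\to g_0$, $g_j^{-1}\to g_0^{-1}$ in $L^{n^2}_{\rm loc}$.*

Part (a) answers Gromov's question in all dimensions. Part (c) answers the question of [MY3] for $p\ge n^2$. I do not claim that this threshold is optimal.

**Corollary 5.** *Let $F:(N^n,g)\to(M^n,g_0)$ be a smooth $1$-Lipschitz surjection of closed manifolds. Let $B\subset M$ be a regular ball of radius $r$ such that $F^{-1}(B)$ is spin and $\operatorname{Vol}N-\operatorname{Vol}M<\operatorname{Vol}B$. Then*
$$\inf_{F^{-1}(B)}(R_g-R_{g_0}\circ F)\le C_nr^{-n-2}(\operatorname{Vol}N-\operatorname{Vol}M).$$

After rescaling the domains, this extends the theorem of [MY2] to spin manifolds of every dimension, with a rate. For diffeomorphisms, no spin assumption is needed.

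### Method

We twist the Dirac operator by the spinor bundle of the target, as in Llarull [Ll] and Goette–Semmelmann [GS]. We add a potential, as in Zhang [Z] and Cecchini–Zeidler [CZ]. Our potential is Witten's [W], built from a very convex function. Convexity absorbs the curvature of $g_0$, whatever its sign, so the resulting inequality loses nothing when $F$ is an isometry (§3). This is the source of the linear rate (§4).

Since $N$ need not satisfy a uniform Sobolev inequality, a spinor could concentrate on small bubbles where $F$ is far from an isometry. A second potential prevents this (§5).

## 2. Preliminaries

Both theorems are scale invariant, so we take $r=2$. If $n$ is odd or $n=2$, we replace $F$ by $F\times\mathrm{id}_{\mathbb R^k}$, with $k=1$ or $k=2$ respectively. We restrict this map to the preimage of the ball of radius $2$ in $B\times\mathbb R^k$, which is a regular ball. This preserves properness, the degree, the bound $\Lambda$ and the infimum to be estimated, and it does not increase $\delta$ pointwise. **In §§2–5 we therefore assume that $n\ge4$ is even.**

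In §§2–4 no bound on $dF$ is assumed, and $c,C$ denote positive constants depending only on $n$.

Use normal coordinates $y$ to identify $B$ with $B_2\subset\mathbb R^n$, and put $s=|y|$. By Rauch's theorem, $g_0$ is uniformly equivalent to the Euclidean metric. Let $E_i$ be the radially parallel orthonormal frame with $E_i(0)=\partial_i$. Then $\sum y^iE_i=s\nabla s$. Also $|\nabla E_i|\le C$, because the connection form in this frame is $v\mapsto\int_0^1t\,\mathrm{Rm}_{ty}(y,v)\,dt$.

On $B_1$ define, using $g_0$,
$$f=\frac{n^4}{1-s^2},\qquad h=|\nabla f|,\qquad V=h^2-\Delta f .$$
The tangential eigenvalues of $\nabla^2s$ lie between $\frac12\cot\frac s2$ and $\frac12\coth\frac s2$. Hence
$$\nabla^2f\ge n^4g_0,\qquad|\nabla^2f|\le C(1+h)^{3/2},\qquad(1+h)^2e^{-f}\le C.\tag{2.1}$$

Let $U=F^{-1}(B_1)$. We regard $f,h,V,\Delta f$ and $\nabla f$ as objects on $U$ by composing with $F$. All other gradients and integrals on $N$ refer to $g$. Fix a regular value $t\in(1,2)$ of $|F|$, and let $N_t=\{|F|\le t\}$, a compact manifold with boundary. Put
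$$P=\inf_N(R_g-R_{g_0}\circ F),\qquad\gamma=\delta+\delta^{2n-2},\qquad m=\int_N\gamma .$$
We may assume $P>0$. Define $J$ by $F^*dv_{g_0}=J\,dv_g$. Then
$$|J-1|\le C\gamma,\qquad F^*dy\ge(c-C\gamma)\,dv_g,\tag{2.2}$$
where $dy$ is the Euclidean volume form.

**Lemma 6.** *For every compactly supported Lipschitz function $\xi\ge0$ on $N$,*
$$\int\xi\le C\,\big|F(\{\xi>0\})\big|^{1/n}\int(1+\delta)^{n-1}|\nabla\xi|+C\int\gamma\xi .$$

*Proof.* For regular values $y$, let $\bar\xi(y)=\sum_{F(x)=y}\xi(x)\operatorname{sgn}J(x)$, and extend $\bar\xi$ by zero. For a smooth vector field $Y$ on $\mathbb R^n$, the area formula and Stokes' theorem give
$$\int\bar\xi\operatorname{div}Y\,dy=-\int_Nd\xi\wedge F^*(\iota_Ydy).$$
So $\bar\xi$ has total variation at most $C\int(1+\delta)^{n-1}|\nabla\xi|$. By Hölder's inequality and the Sobolev inequality for $BV$ functions, $\int_N\xi\,F^*dy=\int\bar\xi\,dy$ is bounded by the first term on the right. Now use (2.2). ∎

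## 3. The Dirac inequality

Let $\Theta$ be a Lipschitz section of $F^*TB$ defined near $\{|F|\le1\}$, and put
$$q=2\langle\nabla f,\Theta\rangle+|\Theta|^2-n|\nabla\Theta|,\qquad q_\pm=\max(\pm q,0).$$

**Proposition 7.** *For every $\eta>0$ there is a Lipschitz function $u\ge0$, compactly supported in $U$, with $\int u^2=1$ and*
$$\frac P4+\int\Big[|\nabla u|^2+\big(V+q-C\delta(1+h)^{3/2}-C\delta^2\big)u^2\Big]\le\eta.\tag{3.1}$$

*Proof.* Let $W=W^+\oplus W^-$ be the complex spinor bundle of $(B,g_0)$. Let $\hat c(v)$ be $\sqrt{-1}$ times Clifford multiplication on $W$. It is odd and self-adjoint, with $\hat c(v)^2=|v|^2$. On the graded tensor product $S_N\hat\otimes F^*W$, it anticommutes with the Clifford multiplication $c$ of $N$, where $c(e)^2=-|e|^2$. Let $D$ be the twisted Dirac operator, and set
$$\Psi=\nabla f+\Theta,\qquad\mathcal D=D+\hat c(\Psi)\quad\text{on }U.$$
For an orthonormal frame $e_i$ of $N$, the Lichnerowicz formula [LM, II.8] gives
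$$\mathcal D^2=\nabla^*\nabla+\tfrac14R_g+|\Psi|^2+\mathcal E(dF)+\sum_ic(e_i)\hat c(\nabla_{e_i}\Theta),\tag{3.2}$$
where, for a linear map $L:T_xN\to T_{F(x)}B$,
$$\mathcal E(L)=\sum_ic(e_i)\hat c\big(\nabla^2f(Le_i)\big)+\mathcal R(L),\qquad\mathcal R(L)=\frac12\sum_{i,j}c(e_i)c(e_j)R^W(Le_i,Le_j).$$

**Step 1: if $L$ is an isometry, then $\mathcal E(L)\ge-\Delta f-\frac14R_{g_0}$.**

Choose the $e_i$ so that $v_i=Le_i$ are eigenvectors of $\nabla^2f$, with eigenvalues $H_i\ge n^4$. Write $c_i=c(e_i)$ and $\hat c_i=\hat c(v_i)$. The operators $Q_i=c_i\hat c_i$ are commuting self-adjoint involutions. Let $\mathcal V$ be the subspace on which all of them equal $-1$. The operator
$$\sum_iH_iQ_i+\Delta f=\sum_iH_i(Q_i+1)$$
vanishes on $\mathcal V$ and is at least $2n^4$ on $\mathcal V^\perp$.

With $R_{ijkl}=\langle \mathrm{Rm}_{g_0}(v_i,v_j)v_k,v_l\rangle$, the formula for the spinor curvature gives
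$$\mathcal R(L)=-\frac18\sum R_{ijkl}\,c_ic_j\hat c_k\hat c_l .$$
For $\psi\in\mathcal V$ we have $\hat c_k\psi=c_k\psi$, and hence $\hat c_k\hat c_l\psi=c_kc_l\psi$ for $k\ne l$. Lichnerowicz's algebraic identity is $\frac18\sum R_{ijkl}c_ic_jc_kc_l=\frac14R_{g_0}$. So the self-adjoint operator $\mathcal R(L)+\frac14R_{g_0}$ also vanishes on $\mathcal V$, and therefore preserves $\mathcal V^\perp$. Its norm is at most $n^4$, since $|\sec|\le\frac14$ implies $|R_{ijkl}|\le1$. Adding the two operators proves the claim.

Comparing $dF$ with a nearest orientation-preserving isometry and using (2.1), we get
$$\mathcal E(dF)\ge-\Delta f-\tfrac14R_{g_0}\circ F-C\delta(1+h)^{3/2}-C\delta^2.\tag{3.3}$$

**Step 2: $\|\mathcal D\psi\|_2/\|\psi\|_2$ can be made arbitrarily small with $\psi$ smooth and compactly supported in $U$.**

Let $\widehat N$ be the double of $N_t$, a closed spin manifold. Give it a smooth metric equal to $g$ near $\{|F|\le1\}$ in the first copy. Define $\widehat F:\widehat N\to S^n=\mathbb R^n\cup\{\infty\}$ to be $F$ on the first copy, and $F$ followed by inversion in $\{s=t\}$ on the second. Smooth it near the seam. Counting preimages of a regular value in $B_1$ shows that $\deg\widehat F=\deg F$.

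Extend $W^+|_{\overline B_t}$ trivially over $S^n$. Extend $W^-$ by gluing it to $W^+$ along $\{s=t\}$, using $\sigma=\hat c(\nabla s)$. Then $\sigma$ extends to an odd self-adjoint involution of $W$ over $S^n\setminus\{0\}$. Extend the unitary connections on $W^\pm$ from a neighbourhood of $\overline B_1$.

The class $[W^+]-[W^-]$ is a Bott generator of $\widetilde K(S^n)$ [ABS], so its Chern character generates $H^n(S^n;\mathbb Z)$. By the Atiyah–Singer theorem [LM, III.13], the graded index of $D$ on $S_{\widehat N}\hat\otimes\widehat F^*W$ is
$$\int_{\widehat N}\widehat A(\widehat N)\,\widehat F^*(\operatorname{ch}W^+-\operatorname{ch}W^-)=\pm\deg F\ne0 .$$

Extend $\Theta$ to $\widehat N$ by cutting it off outside $\{|F|\le1\}$. For $T\ge1$, let $h_T=\min(h,T)$ on $U$ and $h_T=T$ elsewhere. The operator $\mathcal D_T=D+h_T\sigma+\hat c(\Theta)$ is a bounded odd perturbation of $D$. It therefore has a kernel element $\psi_T\in H^1$ with $\|\psi_T\|_2=1$.

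In the rest of this step, $C'$ may depend on everything except $T$. The potential $h_T\sigma$ equals $\hat c(\nabla f)$ where $h\le T$, and it is Lipschitz with $|\nabla(h_T\sigma)|\le C'(1+h_T)^{3/2}$. The integrated Lichnerowicz formula on $\widehat N$ gives
$$\int\big(h_T^2-C'(1+h_T)^{3/2}\big)|\psi_T|^2\le0,\qquad\text{hence}\qquad\int h_T^2|\psi_T|^2\le C'.$$
Thus $\int_{\{h_T\ge T/2\}}|\psi_T|^2\le C'T^{-2}$.

The cutoff $\theta=\min(1,2-2h_T/T)$ has compact support in $U$, and $\mathcal D_T=\mathcal D$ on this support. It equals $1$ where $h_T\le T/2$, and $|\nabla\theta|^2\le C'T$. So $\|\theta\psi_T\|_2\to1$ and $\|\mathcal D(\theta\psi_T)\|_2^2\le C'/T$. Approximation in $H^1$ completes Step 2.

Finally, take such a $\psi$ with $\|\psi\|_2=1$ and $\|\mathcal D\psi\|_2^2\le\eta$, and let $u=|\psi|$. Then (3.2), (3.3) and Kato's inequality $|\nabla u|\le|\nabla\psi|$ give (3.1). ∎

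## 4. Reduction to a coercivity inequality

**Proposition 8.** *There are $A,m_0,C>0$, depending only on $n$, with the following property. Suppose that $m\le m_0$ and that*
$$\int(A\gamma+2q_-)w^2\le\int\Big(\frac14|\nabla w|^2+q_+w^2\Big)\tag{4.1}$$
*for all Lipschitz functions $w$ compactly supported in $U$. Then $P\le C\big(m+\int_Uq_-\big)$.*

*Proof.* Take $u$ from Proposition 7. We compare it with $e^{-f}$, which solves $(-\Delta+V)e^{-f}=0$ on $B_1$. For $K\ge1$ to be chosen, put
$$a=Ke^{-f},\qquad w=(u-a)_+,\qquad\varphi=u^2-w^2 .$$
Then $0\le\varphi\le a^2+2aw$, and $\varphi=a^2+2aw$ where $u>a$. Until $K$ is fixed, constants do not depend on it.

Let $G$ be the $g$-gradient of $f\circ F$, so that $\nabla a=-aG$. Define the vector field $X$ by $\iota_Xdv_g=F^*(\iota_{\nabla f}dv_{g_0})$, so that $\operatorname{div}X=J\Delta f$. In oriented orthonormal frames, $G=dF^{\mathsf T}\nabla f$ and $X=\operatorname{adj}(dF)\nabla f$. The transpose and the adjugate agree on $SO(n)$, and the adjugate is a polynomial of degree $n-1$. Therefore
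$$\big||X|^2-h^2\big|+\big||G|^2-h^2\big|+\big|X\cdot G-h^2\big|+|X-G|^2\le C\gamma h^2.\tag{4.2}$$

Consider the quantity $|\nabla u|^2+X\cdot\nabla\varphi+h^2\varphi$. Almost everywhere on $\{u\le a\}$ we have $\nabla w=0$, and the quantity equals
$$|\nabla u+uX|^2+(h^2-|X|^2)u^2 .$$
On $\{u>a\}$ it equals
$$|\nabla w|^2+2a(X-G)\cdot\nabla w+a^2\big(|G|^2-2X\cdot G+h^2\big)+2aw\big(h^2-X\cdot G\big).$$
By (4.2), in both cases it is at least $\frac12|\nabla w|^2-C\gamma h^2\varphi$. Since $\int X\cdot\nabla\varphi=-\int J\,\Delta f\,\varphi$, we obtain from (2.1) and (2.2)
$$\int\big(|\nabla u|^2+V\varphi\big)\ge\frac12\int|\nabla w|^2-C\int\gamma(1+h)^2\varphi.\tag{4.3}$$

Now write $u^2=\varphi+w^2$ in (3.1). We use (4.3) together with three pointwise bounds:
$$(1+h)^2\varphi\le CK^2+w^2,$$
$$V-C\delta(1+h)^{3/2}-C\delta^2\ge\tfrac12h^2-C_1-C\gamma,$$
$$qu^2\ge q_+w^2-2q_-(K^2+w^2).$$
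The first follows from (2.1). The second, with $C_1=C_1(n)$, follows from (2.1), Young's inequality and $\delta^4\le\gamma$. The third follows from $w\le u\le K+w$. The result is
$$\frac P4+\int\Big[\frac12|\nabla w|^2+\Big(\frac{h^2}2-C_1-C\gamma+q_+-2q_-\Big)w^2\Big]\le\eta+CK^2\Big(m+\int_Uq_-\Big).\tag{4.4}$$

Fix $\zeta\in C_c^\infty(B_1;[0,1])$ equal to $1$ where $\frac12h^2\le C_1+1$, and compose it with $F$. Then
$$\tfrac12h^2-C_1\ge1-(C_1+1)\zeta .$$
On $\Omega=\{\zeta w>0\}$ we have $u\ge cK$, so $\operatorname{Vol}\Omega\le CK^{-2}$. By the area formula, $|F(\Omega)|\le C(K^{-2}+m)$. Moreover,
$$(1+\delta)^{n-1}|\nabla(\zeta w^2)|\le C\big(|\nabla w|^2+(1+\gamma)w^2\big).$$
For $m\le1$, Lemma 6 therefore gives
$$(C_1+1)\int\zeta w^2\le C(K^{-2}+m)^{1/n}\int\big(|\nabla w|^2+w^2\big)+C\int\gamma w^2 .$$
Fix $K$ large and $m_0$ small so that the first coefficient on the right is at most $\frac14$. Then (4.4) becomes, for some $A=A(n)$,
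$$\frac P4+\int\Big[\frac14|\nabla w|^2+(q_+-2q_--A\gamma)w^2\Big]\le\eta+C\Big(m+\int_Uq_-\Big).$$
Apply (4.1) and let $\eta\to0$. ∎

## 5. Proof of Theorem 1

In this section $|dF|\le\Lambda$, and constants depend on $n$ and $\Lambda$. Thus $\gamma$ is bounded and $\gamma\le C\delta$.

**Proposition 9.** *There are $m_1,C>0$ such that, if $m\le m_1$, some $\Theta$ satisfies (4.1) and $\int_Uq_-\le Cm$.*

This implies Theorem 1. If $m\le\min(m_0,m_1)$, Propositions 8 and 9 give $P\le Cm$. Otherwise, apply (3.1) with $\Theta=0$. The coefficient of $u^2$ there is at least $-C$, so $P\le C\le Cm/\min(m_0,m_1)$. In both cases $P\le C\int\delta$.

*Proof of Proposition 9.* If $m=0$, take $\Theta=0$. Otherwise we use a large parameter $\mu$ and a small parameter $\beta$, chosen at the end, and we assume
$$0<m\le m_1:=\beta^{n+2}.$$
The constants $C$ below do not depend on $\mu$ or $\beta$.

**Step 1: a good centre.** Apply the weak $(1,1)$ maximal inequality to the measure $F_*(\gamma\,dv_g)$, which has mass $m$. Together with Sard's theorem, it gives a regular value $z\in B_{1/2}$ of $F$ such that $\rho=|F-z|$ satisfies
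$$\int_{\{\rho\le r\}}\gamma\le Cmr^n\qquad\text{for all }r>0.\tag{5.1}$$
We have $\rho\le3$ and $|\nabla\rho|\le\ell$ for some $\ell=\ell(n,\Lambda)$.

The set $Z=F^{-1}(z)$ is finite, and near $Z$ the function $\rho$ is comparable to the distance from $Z$. The set $\{\rho\le r\}$ contains the ball of radius $r/\ell$ about each point of $Z$. Letting $r\to0$ in (5.1), we get $\gamma\le Cm<\beta/4$ on $Z$, provided $\beta$ is small.

**Step 2: smoothing $\gamma$.** Put $\lambda=4n^2\ell^2$. Let $b\in H^1(N_t)$ solve
$$\int_{N_t}\big(\nabla b\cdot\nabla\xi+\lambda\rho^{-2}(b-\gamma)\xi\big)=0\qquad\text{for all }\xi\in H^1(N_t).\tag{5.2}$$
It exists by the Lax–Milgram theorem and the local Hardy inequality near $Z$; no uniform constant is needed here. The weak maximum principle gives $0\le b\le\sup\gamma$. By elliptic regularity, $b$ is $C^1$ in the interior of $N_t$ away from $Z$.

We claim that $b<\beta/2$ near $Z$. Let $d$ be the distance from a point of $Z$. On a small ball about this point, $\gamma\le\beta/4$, $\Delta_g d^2\le4n$ and $\rho\le\ell d$. So $\beta/4+kd^2$ is a supersolution of (5.2) there for every $k>0$. For large $k$ it dominates $b$ on the boundary of the ball, and hence inside. This proves the claim.

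**Step 3: $b$ is small at every scale.** This is an Agmon-type estimate. Let $\omega=\min(1,(r/\rho)^n)$, so that $|\nabla\omega|^2\le\lambda\omega^2/(4\rho^2)$. Test (5.2) with $\omega^2b$, and use
$$2\omega b|\nabla\omega||\nabla b|\le\tfrac12\omega^2|\nabla b|^2+2b^2|\nabla\omega|^2,\qquad b\gamma\le\tfrac14b^2+\gamma^2 .$$
This gives
$$\int_{N_t}\omega^2\Big(\frac12|\nabla b|^2+\frac{\lambda b^2}{4\rho^2}\Big)\le\lambda\int_{N_t}\frac{\omega^2\gamma^2}{\rho^2}\le Cmr^{n-2}.$$
The last inequality follows from $\gamma^2\le C\gamma$ by summing (5.1) over dyadic annuli; the sum converges because $n>2$. Consequently, for all $r>0$,
$$\operatorname{Vol}\{b>\beta/2,\ \rho\le r\}\le C\beta^{-2}mr^n\le C(\beta r)^n.\tag{5.3}$$
Taking $r=3$ in the weighted estimate also gives
$$\int_{N_t}\big(|\nabla b|^2+b^2\rho^{-2}\big)\le Cm.\tag{5.4}$$

**Step 4: a Hardy inequality.** Let $w$ be Lipschitz and compactly supported in $U$. Put
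$$\mathcal H=\int\Big(|\nabla w|^2+\frac{w^2}{\rho^2}\Big),\qquad I=\int_{\{b\ge2\beta\}}\frac{w^2}{\rho^2}.$$
Test (5.2) with $w^2/(b+\beta)$, as in Moser's logarithmic estimate. Young's inequality gives
$$\int\Big(\frac{|\nabla b|^2}{2(b+\beta)^2}+\frac{\lambda\gamma}{\rho^2(b+\beta)}\Big)w^2\le\int\Big(2|\nabla w|^2+\frac{\lambda w^2}{\rho^2}\Big).$$
Hence
$$\int_{\{b\le3\beta\}}\Big(\frac{|\nabla b|^2}{\beta^2}+\frac{\gamma}{\beta\rho^2}\Big)w^2\le C\mathcal H,\qquad\int\frac{\gamma w^2}{\rho^2}\le C\beta\mathcal H+CI.\tag{5.5}$$

The Euclidean field $Y=(y-z)/|y-z|^2$ has divergence $(n-2)|y-z|^{-2}$. Apply Stokes' theorem to $w^2F^*(\iota_Ydy)$. The boundary terms around $Z$ vanish in the limit because $n>2$, so
$$(n-2)\int\frac{w^2}{\rho^2}\,F^*dy\le C\int\frac{|w||\nabla w|}{\rho}.$$
By (2.2) and Young's inequality, $\mathcal H\le C\int|\nabla w|^2+C\int\gamma w^2\rho^{-2}$. For small $\beta$, (5.5) now gives
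$$\mathcal H\le C\int|\nabla w|^2+CI.\tag{5.6}$$

**Step 5: the transition region.** Let $\Gamma=\{\beta<b<2\beta\}$. We claim that
$$\int_\Gamma\frac{w^2}{\rho^2}\le C\beta\mathcal H.\tag{5.7}$$
Let $\tau=\tau(b)\in[0,1]$ be a cutoff that equals $1$ for $b\in[\beta,2\beta]$, vanishes for $b\notin(\beta/2,3\beta)$, and has $|\tau'|\le C/\beta$. Let $\theta_j(\rho)$, $j\in\mathbb Z$, be a partition of unity with $\theta_j$ supported in $[2^{j-1},2^{j+1}]$ and $|\theta_j'|\le C2^{-j}$.

Put $\xi_j=\theta_j\tau w^2\rho^{-2}$. By (5.3), $|F(\{\xi_j>0\})|^{1/n}\le C\beta2^j$. Apply Lemma 6 to each $\xi_j$ and sum:
$$\int\frac{\tau w^2}{\rho^2}\le C\beta\int\Big(\frac{|\nabla\tau|w^2}{\rho}+\frac{|w||\nabla w|}{\rho}+\frac{w^2}{\rho^2}\Big)+C\int\frac{\gamma\tau w^2}{\rho^2}.$$
By Cauchy–Schwarz and the first inequality of (5.5), the right side is at most $C\beta\mathcal H$.

**Step 6: the potential.** Let $\chi=\min\big(1,(b/\beta-1)_+\big)$ and
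$$\Theta=\frac{\mu\chi}{\rho^2}\sum_i(F^i-z^i)\,E_i\circ F .$$
By Step 2, $\Theta$ vanishes near $Z$ and is Lipschitz near $\{|F|\le1\}$.

The quantity $\langle\nabla f,\sum(y^i-z^i)E_i\rangle=(h/s)\,y\cdot(y-z)$ is nonnegative for $s\ge\frac12$ and bounded for $s\le\frac12$. Using also $|\nabla E_i|\le C$, we find that almost everywhere in $U$,
$$q\ge\frac{\mu^2\chi^2}{\rho^2}-C\mu\Big(\frac{\chi}{\rho^2}+\frac{|\nabla\chi|}{\rho}\Big).$$
We have $\nabla\chi=0$ almost everywhere outside $\Gamma$. So, for large $\mu$,
$$q_+\ge\frac{\mu^2}{2\rho^2}\mathbf 1_{\{b\ge2\beta\}},\qquad q_-\le C\mu\Big(\frac1{\rho^2}+\frac{|\nabla b|}{\beta\rho}\Big)\mathbf 1_\Gamma.\tag{5.8}$$

Since $b>\beta$ on $\Gamma$, (5.4) gives $\int_Uq_-\le C\mu\beta^{-2}m$. Cauchy–Schwarz, (5.5) and (5.7) give $\int q_-w^2\le C\mu\beta^{1/2}\mathcal H$. Combining the latter with (5.5), (5.6) and $\rho\le3$, we get
$$\int(A\gamma+2q_-)w^2\le C_2\,\mu\beta^{1/2}\Big(\int|\nabla w|^2+I\Big)+C_2I,$$
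with $C_2=C_2(n,\Lambda)$.

First fix $\mu$ so large that (5.8) holds and $\mu^2/2\ge C_2+\frac14$. Then fix $\beta$ so small that Steps 1 and 4 apply and $C_2\mu\beta^{1/2}\le\frac14$. Since $\int q_+w^2\ge\mu^2I/2$, inequality (4.1) follows. Both parameters depend only on $n$ and $\Lambda$, so the bound on $\int_Uq_-$ has the required form. ∎

## 6. Proof of Theorem 2

Here $n\ge3$ is the original dimension, $r=2$, $F=\mathrm{id}$ and $\varepsilon\le1$. Lebesgue norms refer to $g_0$. Put $e=|g-g_0|+|g^{-1}-g_0^{-1}|$, so that $\|e\|_{n^2}\le C\varepsilon$.

The eigenvalues $\sigma_i^2$ of $g$ relative to $g_0$ lie in $[(1+e)^{-1},1+e]$. Hence $\delta\le\min(e,\sqrt e)$ and $dv_g\le(1+e)^{n/2}dv_{g_0}$. With $\bar\gamma=2(\delta+\delta^{2n})$, this gives
$$\bar\gamma\,dv_g\le C(e+e^{3n/2})\,dv_{g_0},\qquad\|e+e^{3n/2}\|_{2n/3}\le C\varepsilon .$$
In particular $\int\bar\gamma\,dv_g\le C\varepsilon$. Since $\sigma_i^{-2}\prod_k\sigma_k\ge(1+e)^{-n/2}$, we also have
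$$|dw|_g^2\,dv_g\ge(1+e)^{-n/2}|dw|_{g_0}^2\,dv_{g_0}.$$
For $w$ Lipschitz and compactly supported in $B$, the inequalities of Hölder and Sobolev now give
$$\begin{aligned}\int\bar\gamma w^2dv_g&\le C\varepsilon\|w\|^2_{4n/(2n-3)}\le C\varepsilon\|dw\|^2_{4n/(2n+1)}\\&\le C\varepsilon\,\big\|(1+e)^{n/4}\big\|_{4n}^2\int|dw|_g^2\,dv_g\le C\varepsilon\int|dw|_g^2\,dv_g .\end{aligned}$$

If $n$ is even, then $\gamma\le\bar\gamma$. If $n$ is odd, the function $\gamma$ of the $(n+1)$-dimensional product from §2 is also at most $\bar\gamma$, and we integrate the last inequality over the slices. In both cases $m\le C\varepsilon$, and for small $\varepsilon$ inequality (4.1) holds with $\Theta=0$. Proposition 8 gives $P\le C\varepsilon$. ∎

## 7. The corollaries and sharpness

*Proof of Corollary 3.* (a) Suppose first that the metrics are smooth. There is $c>0$ such that the $g_0$-geodesic ball of radius $cr$ about $x$ is regular and lies in $B_r(x)$. This $c$ depends only on a $C^2$ bound and a positive lower bound for $g_0$ on $B_{3/4}$. Indeed, these bounds control the curvature and, through the geodesic equation, keep $d\exp_x$ close to the identity on a ball of uniform size.

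Apply Theorem 1 to the identity map of this geodesic ball. We have $\delta\le C|g-g_0|$ and $dv_g\le C\,dx$, so Hölder's inequality gives (a). For $C^2$ metrics, mollify both. This preserves the bi-Lipschitz inequalities and converges locally in $C^2$, so the estimate passes to the limit.

(b) Apply (a), after translation and scaling, to a fixed ball on which $R_{g_0}\le R_{g_0}(0)$.

(c) Let $\varepsilon=\|g-g_0\|_{L^p}$, which is bounded in terms of $n$ and $\Lambda$. We may assume $\varepsilon>0$. For small $r$, (a) gives
$$\inf R_g\le R_{g_0}(0)+Cr^k+Cr^{-2-n/p}\varepsilon .$$
Take $r=c\,\varepsilon^{1/(k+2+n/p)}$. ∎

*Proof of Corollary 4.* Fix a relatively compact regular ball $B$. In cases (a) and (b), the functions $\delta_j$ of the identity maps $(B,g_j)\to(B,g_0)$ are uniformly bounded and tend to $0$ in measure. The densities $dv_{g_j}/dv_{g_0}$ tend to $1$ in $L^1(B)$, by bounded convergence in (a) and by Scheffé's lemma in (b). Hence $\int_B\delta_j\,dv_{g_j}\to0$.

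Theorem 1, or Theorem 2 in case (c), now gives $\inf_B(\kappa-R_{g_0})\le0$. Shrink $B$ to an arbitrary point. ∎

*Proof of Corollary 5.* Put $v=\operatorname{Vol}N-\operatorname{Vol}M$. Since $F$ is a $1$-Lipschitz surjection, $\operatorname{Vol}F^{-1}(M\setminus B)\ge\operatorname{Vol}(M\setminus B)$. Therefore
$$\operatorname{Vol}F^{-1}(B)\le\operatorname{Vol}B+v<2\operatorname{Vol}B .$$
If the degree over $B$ were zero, every regular value in $B$ would have at least two preimages, contradicting this bound. Orient $B$ so that the degree is at least $1$.

Pointwise, $\delta\le2(1-J)$. Indeed, if $J\ge0$, then $1-\delta$ is the least singular value of $dF$, which is at least $J$. If $J<0$, we use $\delta\le2$. Hence
$$\int_{F^{-1}(B)}\delta\le2\big(\operatorname{Vol}F^{-1}(B)-\operatorname{Vol}B\big)\le2v,$$
and Theorem 1 applies. ∎

**Sharpness.** For $g=e^{2\phi}g_0$,
$$R_g=e^{-2\phi}\big(R_{g_0}-2(n-1)\Delta\phi-(n-1)(n-2)|\nabla\phi|^2\big).$$

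1. *The linear rate in Corollary 3(a) is optimal for every $g_0\in C^2(\overline{\mathbb B})$.* Take $\phi=-ae^{Lx_1}$ with $L$ large and fixed. As $a\downarrow0$, we have $R_g-R_{g_0}\ge ca$ everywhere, while $\|g-g_0\|_{C^0}\le Ca$.

2. *The exponent in Corollary 3(c) is optimal whenever $R_{g_0}(x)\ge R_{g_0}(0)+c|x|^k$ on $\mathbb B$.* We adapt the example of [MY1]. Choose $\theta\in C_c^\infty(\mathbb B)$ equal to $-|x|^2$ on $B_{1/2}$, and let $\phi=ar^{k+2}\theta(x/r)$. Then
$$R_g-R_{g_0}=-2(n-1)\,ar^kg_0^{ij}\,(\partial_i\partial_j\theta)(x/r)+O(r^{k+1}).$$
For small $r$, this is at least $c\,ar^k$ on $B_{r/2}$ and at least $-Car^k$ elsewhere. For a small fixed $a$, it follows that $\inf R_g\ge R_{g_0}(0)+c'r^k$, while $\|g-g_0\|_{L^p}\le Cr^{k+2+n/p}$.

3. *The bound on $dF$ in Theorem 1 cannot simply be omitted.* Let $g_0$ be flat, let $F=\mathrm{id}$, and let $g$ be $a^2$ times the metric of a fixed spherical cap. As $a\to0$, we have $R_g\to\infty$, while $\int\delta\,dv_g=O(a^{n-1})$.
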